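\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\title[Local-global principle for zero-cycles]{Local-global principle for zero-cycles on separably rationally connected varieties}
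\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective separably rationally connected variety over a global function field. We prove that a family of local zero-cycle classes on $X$ comes from a global zero-cycle exactly when it is orthogonal to the Brauer group. This establishes Conjecture (E) for $X$ at every prime, including the characteristic, with no hypothesis on the existence of a regular model.

The proof also shows that one-cycles modulo algebraic equivalence on a smooth projective separably rationally connected variety over an algebraically closed field of characteristic $p$ form a finitely generated group, which is detected by flat cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We begin with some conventions. Varieties are separated, geometrically integral and of finite type over a field. A smooth projective variety is \emph{separably rationally connected}, or \emph{SRC}, if over the algebraic closure it receives a very free map from $\PP^1$. For a variety $Y$ over an algebraically closed field, $A_1(Y)$ is the group of one-cycles with proper support modulo algebraic equivalence. The families that define this equivalence are required to be proper over their base.

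Cohomology with coefficients in $\mu_n$ is flat cohomology. A class in $H^2(Y,\mu_n)$ has a degree in $\ZZ/n$ on every proper curve, and this degree factors through $A_1(Y)$. For an abelian group $M$ we put $M/n=M/nM$ and $\widehat M=\varprojlim_n M/n$, where $n$ runs over all positive integers.

\subsection{The local-global principle for zero-cycles}
Let $K$ be the function field of a curve over a finite field of characteristic $p$, with completions $K_v$. The next conjecture goes back to Colliot-Th\'el\`ene, Sansuc, Kato and Saito; see \cite{CT,Wi}.

\begin{conj}[Conjecture (E)]\label{conj:E}
For every smooth projective variety $X$ over $K$, the complex
\[
\widehat{\CH_0(X)}\to\prod_v\widehat{\CH_0(X_{K_v})}\to\Hom(\Br(X),\QQ/\ZZ)
\]
defined by the Brauer--Manin pairing is exact.
\end{conj}

Tian \cite{Ti} proved its prime-to-$p$ part for geometrically rational surfaces. Our main result removes the restriction on the dimension and the restriction on the prime.

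\begin{thm}\label{thm:main}
Let $X$ be a smooth projective SRC variety over $K$. Then
\[
\CH_0(X)\to\prod_v\CH_0(X_{K_v})\to\Hom(\Br(X),\QQ/\ZZ)
\]
is exact, and Conjecture \ref{conj:E} holds for $X$.
\end{thm}

In particular, the Brauer--Manin obstruction is the only obstruction to the existence of a zero-cycle of degree one on $X$.

\subsection{Geometric results}
Two geometric theorems enter the proof. Both hold without inverting $p$.

\begin{thm}\label{thm:curve}
Let $F$ be the function field of a curve over an algebraically closed field, and let $X$ be a smooth projective SRC variety over $F$. Then $\deg:\CH_0(X)\to\ZZ$ is an isomorphism. Moreover, the higher Chow group $\CH_0(X,1)$ is generated by the classes $\Nm_{F'/F}(z\cdot u)$, where $F'/F$ is finite, $z\in\CH_1(X_{F'})$ and $u\in F'^*$.
\end{thm}

\begin{thm}\label{thm:flat}
Let $X$ be a smooth projective SRC variety over a field $L$ of characteristic $p$ that is either global or algebraically closed. Then $A_1(X_{\bar L})$ is finitely generated. For every $n\ge1$, every Galois invariant homomorphism $A_1(X_{\bar L})\to\ZZ/n$ is the degree function of a class in $H^2(X,\mu_n)$.
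\end{thm}

The prime-to-$p$ part of Theorem \ref{thm:flat} is due to Tian and Xu \cite{TX}, and we quote it from them. We prove the $p$-primary part.

\subsection{Method of proof}
To prove Theorem \ref{thm:curve}, we degenerate a double cover of the curve to two copies of it. A connectedness argument shows that any class on the general cover has the same specialization on both copies. Deformation theory shows that the two specializations can be chosen independently. This is inspired by the comparison of two degenerations of a genus one curve in \cite{TX}.

For Theorem \ref{thm:flat} we cover $X$ by families of very free curves, as in \cite{TX}. Theorem \ref{thm:curve} produces a \v Cech cocycle on a generic complete intersection curve. A Lefschetz lemma for $\mu_{p^r}$-torsors extends it to $X$.

For Theorem \ref{thm:main} we work on a smooth but non-proper model $V$ of $X$, whose bad fibers are disjoint unions of affine spaces. Theorem \ref{thm:curve} gives a one-cycle on $V$, over the algebraic closure of the constant field, with the required local behavior. Its class is Frobenius invariant up to a vertical class. By Theorem \ref{thm:flat}, the Brauer--Manin condition allows us to remove this error. Finally we descend the class to the finite field, by adapting the method of Koll\'ar and Tian \cite{KT} to $V$.

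\subsection{Related work}
Saito \cite{Sa} and Colliot-Th\'el\`ene \cite{CT} deduced a cohomological form of Conjecture \ref{conj:E} at a prime $\ell\ne p$ from the integral Tate conjecture for one-cycles on a smooth projective model. In this form one approximates only the \'etale cohomology classes of the local cycles. Tian \cite{Ti} took this route for rational surfaces, and passed to Chow groups by means of \cite{EW}.

The closest earlier result is \cite[Theorem 1.4]{TX}. It proves the cohomological form, for $\ell\neq p$, for SRC varieties that have a projective model smooth over the finite field. Theorem \ref{thm:main} concerns the Chow groups themselves, includes $p$, and needs no such model. For one-cycles on complex rationally connected varieties, see also \cite{HW}.

\subsection{Structure of the paper}
Section \ref{sec:pre} collects standard facts. Theorems \ref{thm:curve} and \ref{thm:flat} are proved in Sections \ref{sec:curve} and \ref{sec:flat}. Section \ref{sec:model} studies one-cycles on $V$, and Section \ref{sec:proof} proves Theorem \ref{thm:main}. Section \ref{sec:ex} contains examples and remaining questions.

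\section{Preliminaries}\label{sec:pre}

\subsection{Very free curves}
\begin{thm}\label{thm:known}
Let $X$ be a smooth projective SRC variety over a field $L$.
\begin{enumerate}
\item \cite[Theorem 3]{Ko03} There is an open subscheme $P\subset\Hom(\PP^1,X)$ of very free maps such that the evaluation $P\to X\times X$ at $0$ and $\infty$ is smooth and surjective, with geometrically irreducible fibers.
\item \cite{dJS} If $L$ is the function field of a curve over an algebraically closed field, then $X(L)\neq\emptyset$.
\item \cite[Theorem 5]{KS} If $L$ is a local field and $X$ has smooth projective SRC reduction, then $\deg:\CH_0(X)\to\ZZ$ is injective.
\item \cite[Theorem 8]{KT} If $L$ is discretely valued with algebraically closed residue field and $X$ has smooth projective SRC reduction $X_0$, then the specialization $A_1(X_{\bar L})\to A_1(X_0)$ is surjective.
\item \cite[Theorems 1.6, 1.7]{TX} If $L$ is algebraically closed and $n$ is invertible in $L$, then $H^2(X,\mu_n)\to\Hom(A_1(X),\ZZ/n)$ is bijective.
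\end{enumerate}
\end{thm}
In (5), injectivity is stated in \cite{TX} for prime $n$. The general case follows by d\'evissage.

\begin{lem}[Koll\'ar]\label{lem:open}
Let $Y$ be a smooth quasi-projective variety over a local field $L$. Suppose that $y\in Y(L)$ lies on a very free curve of $Y_{\bar L}$. Then there is $\epsilon>0$ such that, for every finite extension $L'/L$, all points of $Y(L')$ within distance $\epsilon$ of $y$ are $R$-equivalent to $y$.
\end{lem}
\begin{proof}
Smoothing a comb of conjugate very free curves gives a very free curve through $y$ defined over $L$ \cite{Ko99}. This construction does not use properness of $Y$. Deform the curve with a second point fixed. Evaluation at the first point is smooth, so Hensel's lemma applies.
\end{proof}

\subsection{Chains and specialization}\label{sec:chains}
Let $X$ be a smooth projective variety over a field $F$. For a field $L\supset F$ we use the complex of \cite{Ro},
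\[
C_i(L)=\bigoplus_{x\in X_L,\ \dim x=i}K_i^M(L(x)),\qquad \partial:C_i(L)\to C_{i-1}(L).
\]
Its homology in degree $i=0,1$ is $\CH_0(X_L,i)$. A \emph{chain} is an element of $C_1(L)$. A proper $L$-curve $C\to X$ with an invertible rational function $u$ defines a chain $(C,u)$ by push-forward, components being counted with their multiplicities.

A chain is \emph{constant} if it is a sum of chains $\Nm_{L'/L}(z\cdot u)$, with $L'/L$ finite, $z$ a one-cycle on $X_{L'}$ and $u\in L'^*$. Equivalently, it is a sum of chains $(C,u)$ with $u$ algebraic over $L$.

Let $w$ be a divisorial valuation of a finitely generated extension $L$ of $F$, with uniformizer $\pi$ and residue field $\kappa(w)$. We have a residue map and specialization maps
\[
\partial_w:C_1(L)\to Z_1(X_{\kappa(w)}),\qquad s_w=\partial_w\circ\{\pi\}:C_i(L)\to C_i(\kappa(w)).
\]
Up to sign they commute with the differentials and with proper push-forward. We normalize signs so that $s_w$ is reduction on elements with good reduction. Write $z_{w'}$ for the specialization of a cycle $z$. Then
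\begin{equation}\label{eq:const}
\begin{split}
\partial_w\Nm(z\cdot u)&=\sum_{w'|w}w'(u)\Nm(z_{w'}),\\
s_w\Nm(z\cdot u)&=\sum_{w'|w}\Nm\bigl(z_{w'}\cdot\partial_{w'}\{\pi,u\}\bigr).
\end{split}
\end{equation}

Fix $n\geq 1$. Put $M_0(L)=\CH_0(X_L)/n$, and let $M_1(L)$ be the quotient of $H_1(C_*(L)/n)$ by the constant chains. Changing $\pi$ changes $s_w$ of a chain by a constant chain. So $s_w$ induces a canonical map $M_i(L)\to M_i(\kappa(w))$.

\begin{lem}\label{lem:sp}
Let $i\in\{0,1\}$.
\begin{enumerate}
\item Let $\Delta$ be a smooth projective curve over an algebraically closed field $\kappa\subset F$, and let $\alpha\in M_i(F(\Delta))$. Then $s_\delta\alpha$ is independent of $\delta\in\Delta(\kappa)$.
\item Let $\Delta_1,\Delta_2$ be curves on an $F$-surface $Q$ that cross transversally at a smooth rational point $\delta$. Then $s_\delta s_{\Delta_1}=s_\delta s_{\Delta_2}$ on $M_i(F(Q))$.
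\end{enumerate}
\end{lem}
\begin{proof}
As $L$ varies, the homology groups of Rost's complexes of $X_L$ form a cycle module \cite[\S7]{Ro}.

For (1), the group $\Pic^0(\Delta)$ is divisible. So there is $g\in\kappa(\Delta)$ with $\dv g\equiv\delta-\delta'$ modulo $n$. Apply reciprocity to $\{g\}\alpha$. Up to constant chains, the residue at a point $x\in\Delta(\kappa)$ is $\ord_x(g)s_x\alpha$. At any other closed point $g$ is a unit, so the residue is a constant chain (zero if $i=0$).

For (2), let $x_1,x_2$ be local equations of the curves and apply $\partial\circ\partial=0$ to $\{x_1,x_2\}\alpha$ at $\delta$. The two curves contribute the two iterated specializations, with opposite signs. Any other curve $D$ contributes a residue of $\{x_1,x_2\}\partial_D\alpha$. This is a constant chain because $\partial_D\alpha$ is a one-cycle (zero if $i=0$).
\end{proof}

\subsection{Decomposition of the diagonal}
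\begin{lem}\label{lem:dd}
Let $X$ be a smooth projective SRC variety over a field $F$. There is $N>0$ with the following properties.
\begin{enumerate}
\item $N$ kills the degree zero part of $\CH_0(X)$.
\item Every element of $N\cdot\CH_0(X,1)$ is the class of a constant chain.
\item There are finitely many divisors $D_j$ and one-cycles $\gamma_j$ on $X_{\bar F}$ such that $Nz=\sum_j(z\cdot D_j)\gamma_j$ for all $z\in A_1(X_{\bar F})$.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite{BS}, $N\Delta_X=X\times\zeta+\Gamma$, where $\zeta$ is a zero-cycle and $\Gamma$ is supported on $D\times X$ for a divisor $D$. This gives (1). The first term acts by zero in (2) and (3).

For (2), use the moving lemma for higher Chow groups to represent a class by $\sum(C,u)$, where no $C$ lies in $D$ and the zeros and poles of $u$ avoid $D$. Its image under $\Gamma$ is a sum of terms $\Nm(z_y\cdot u(y))$. Here $y$ runs over the points of the normalized curves that lie on $D$, and $z_y$ is a one-cycle. For (3), move $z$ so that it meets the components $D_j$ of $D_{\bar F}$ only at general points. Take for $\gamma_j$ the fiber of $\Gamma$ at a general point of $D_j$.
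\end{proof}

\section{Zero-cycles over function fields of curves}\label{sec:curve}
In this section $F=\kappa(T)$, where $T$ is a smooth projective curve over an algebraically closed field $\kappa$, and $X$ is a smooth projective SRC variety over $F$.

\subsection{A hexagon}
Choose $h\in F$ with $dh\neq0$. Let $l_0,l_1$ be homogeneous coordinates on $\PP^1$ and put $l_2=hl_0+(h+1)l_1$. The equation
\begin{equation}\label{eq:net}
a\,l_1l_2+b\,l_0l_2+c\,l_0l_1=0
\end{equation}
defines a surface $Q\subset\PP^2_F\times\PP^1$, which is a double cover of $\PP^2_F$.

Over each side of the triangle $abc=0$ the cover splits into two sections. For instance, over $c=0$ they are $l_2=0$ and $al_1+bl_0=0$. The two sections meet at a single point. This point is not defined over $\kappa$, because no ratio of two of the elements $1,h,h+1$ lies in $\kappa$. Over the vertices there are six points, namely the pairs $(l_il_j,\,l_i=0)$. One section over each side keeps the chosen factor $l_i$ fixed, and the other keeps the factor $l_j$ fixed. Hence the six sections form a \emph{connected} hexagon.

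Let $\kappa'$ be a finite extension of $\kappa(\PP^2)$, and let $w$ be a valuation of $\kappa'$ above the side $c=0$. Let $L'$ be the function field of the base change of $Q$ to $\kappa'$. (Step 2 of Section \ref{sec:lift} shows that this base change is integral.) The two sections over $c=0$ give valuations $w_1,w_2$ of $L'$, both with residue field $\kappa(w)(T)$.

\begin{prop}\label{prop:hex}
Let $\alpha\in M_i(L')$. Suppose that $s_{w_j}\alpha$ is the image of $\alpha_j\in M_i(F)$ for $j=1,2$. Then $\alpha_1=\alpha_2$.
\end{prop}
\begin{proof}
Let $\Pi\to\PP^2_\kappa$ be a smooth projective model of $\kappa'$ on which the preimage of the triangle has simple normal crossings. The preimage of each side is connected, being the support of a nef and big divisor. So the preimage of the hexagon in $Q\times_{\PP^2}\Pi$ is a union of curves $\Delta_F$, with $\Delta$ defined over $\kappa$, and it is connected through crossings at $\kappa$-points. At all $\kappa$-points of these curves the surface is \'etale over $\Pi_F$.

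By Lemma \ref{lem:sp}, the element $s_\delta s_\Delta\alpha\in M_i(F)$ depends neither on the curve nor on $\delta\in\Delta(\kappa)$. On the curves that correspond to $w_1$ and $w_2$ it equals $\alpha_1$ and $\alpha_2$.
\end{proof}

\subsection{Two auxiliary lemmas}
\begin{lem}\label{lem:polygon}
Let $\lambda\in C_1(F)$ satisfy $\partial\lambda=0$. There are a nodal $\kappa$-curve $W_0$, a finite flat morphism $\mc Z\to (W_0)_F$ and a morphism $g:\mc Z\to X$ such that:
\begin{enumerate}
\item $W_0$ is a polygon, whose first side is $\PP^1$ with nodes at $0$ and $\infty$, and whose other sides are affine lines;
\item up to a constant chain, $\lambda=(\mc Z|_{\PP^1},\tau)$, where $\tau$ is the coordinate on $\PP^1$;
\item over the other sides $g$ has finite image.
\end{enumerate}
\end{lem}
\begin{proof}
Discard the constant terms of $\lambda=\sum(C_j,u_j)$ and take the $C_j$ normal. Then $\coprod C_j\to\PP^1_F$ is finite and flat. Its fibers at $0$ and $\infty$ push forward to the same cycle on $X$. It remains to join these two finite $X$-schemes by families over affine lines that have finite image in $X$.

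Let $\Spec A\to X$ be one of them, and let $I$ be the nilradical of $A$. The extended Rees algebra of $I$ is an $A$-algebra that is finite and flat over $F[\tau]$. It joins $A$ to $\mathrm{gr}_IA$, and $\Spec\mathrm{gr}_IA\to X$ factors through reduced points $x$. Next let $A'$ be a finite $F(x)$-algebra. The family $F(x)+\tau A'[\tau]$ joins $A'$ to the square zero extension of $F(x)$ of the same dimension. The resulting scheme depends only on the cycle.
\end{proof}

The next lemma is a version of N\'eron's dilatation.

\begin{lem}\label{lem:dil}
Let $R$ be a ring and $\delta\in R$ a non-zero-divisor. Let $Y$ be an affine scheme, \'etale over $\AAA^d_{R[1/\delta]}$, with a section above the origin. Then $Y$ has a smooth affine model over $R$ to which the section extends.
\end{lem}
\begin{proof}
Let $y$ be the coordinates on $\AAA^d$. After a change of variables, $Y$ is defined by equations $z_j=q_j(y,z)$, one for each additional variable $z_j$, where $q_j$ has only terms of degree at least two. The section is $y=z=0$. Substitute $y=\delta^Ny'$ and $z=\delta^Nz'$. For large $N$ the equations become $z_j'=\delta q_j'(y',z')$ with $q_j'\in R[y',z']$. They define the required model.
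\end{proof}

\subsection{Proof of Theorem \ref{thm:curve}}\label{sec:lift}
Choose $x_0\in X(F)$, and take for $n$ the integer $N$ of Lemma \ref{lem:dd}. Since $C_0(F)$ is torsion free, that lemma reduces us to two claims.
\begin{itemize}
\item[($i=0$)] For every closed point $x$, the class $\lambda=x-\deg(x)x_0$ is zero in $M_0(F)$.
\item[($i=1$)] Every chain $\lambda$ with $\partial\lambda=0$ is zero in $M_1(F)$.
\end{itemize}
By Proposition \ref{prop:hex}, it suffices to construct $\alpha$ with specializations $\lambda$ and $0$.

For $i=1$ take $W_0,\mc Z,g$ from Lemma \ref{lem:polygon}. For $i=0$ put $W_0=\Spec\kappa$ and $\mc Z=\Spec F(x)$, and call the point of $W_0$ a node. We freely replace parameter curves by affine neighborhoods of their nodes.

\emph{1. Models of the Weil restriction.}
Let $Y\to (W_0)_F$ be the Weil restriction of $X\times_F\mc Z$ along $\mc Z\to(W_0)_F$. It is smooth and quasi-projective, with geometrically irreducible fibers. The maps $g$ and $x_0$ give sections $f_1$ and $f_2$.

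The Weil restriction $P_Y$ of the family $P$ in Theorem \ref{thm:known} has the properties of Theorem \ref{thm:known}(1) on each fiber of $Y$. Indeed, its evaluation map is smooth, and its geometric fibers are towers of affine bundles over products of fibers of $P\to X\times X$.

Spread $\mc Z$, $Y$ and $P_Y$ out over the complement of a Cartier divisor $A\subset T\times W_0$ that is finite over $W_0$. After enlarging $A$, each $f_j$ has an affine neighborhood with \'etale coordinates vanishing on $f_j$. By Lemma \ref{lem:dil}, $Y$ extends to a smooth separated scheme $Y_j\to T\times W_0$ in which $f_j$ is a section.

\emph{2. The degenerating double cover.}
Put $\beta=b/a$ and $s=c/a$. Let $\kappa_1$ be the algebraic closure of $\kappa(\beta)$, and let $O$ be the henselization of $\kappa_1[\sqrt s]$ at the origin. Equation \eqref{eq:net} defines a double cover of $T_O$. Its closed fiber consists of two copies $T_1,T_2$ of $T_{\kappa_1}$. They cross transversally above the points where $h/(h+1)=\beta$. These points are transcendental over $\kappa$, so we may assume that they avoid $A$.

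Each crossing is smoothed, with local equation $x_1x_2=s$. Hence the generic fiber is smooth and geometrically connected. Blow up the crossings. We get a regular semistable curve $\mc C\to\Spec O$, whose closed fiber $\mc C_0$ consists of $T_1$, $T_2$ and some rational bridges between them.

\emph{3. Smoothing combs.}
For a point of $(W_0)_{\kappa_1}$, consider the smooth scheme over $\mc C_0$ that is $Y_j$ over $T_j$ and the pull-back of $Y$ over the bridges. Take its product with $\PP^1$. We form a comb in this product. Its handle is the section given by $(f_j,0)$ on $T_j$ and by a member of $P_Y$ on each bridge. Its teeth are graphs of members of $P_Y$, attached at $m$ fixed general points of each $T_j$.

The tangent directions of the possible teeth span the normal space of the handle. The normal bundle $\mc N$ of the comb is nef on the teeth and on the bridges. By the usual computation \cite[Lemma 2.6]{GHS}, for large $m$ we can therefore choose a comb with $H^1(\mc N)=0$ above each node of $W_0$.

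The space of all combs is smooth over $(W_0)_{\kappa_1}$ with geometrically irreducible fibers. So above each side we can join the two chosen combs by a smooth irreducible curve mapping to this space. Glue these curves into a polygon $W_1\to(W_0)_{\kappa_1}$; for $i=0$, $W_1$ is a point. After shrinking, $H^1(\mc N)=0$ everywhere on $W_1$.

Henselize $W_1\times\Spec O$ along its closed fiber. Over this base the preimage of $A$ in $\mc C\times W_1$ splits into two disjoint parts, one for each $T_j$. Let $\mc Y$ be the smooth separated model that equals $Y_j$ near the $j$-th part. Since $W_1$ is affine and $H^1(\mc N)=0$, the family of combs deforms formally in $\mc Y\times\PP^1$. By Grothendieck's existence theorem and approximation for henselian pairs, it deforms over an \'etale neighborhood $\mc W$ of $W_1$ in $W_1\times\Spec O$.

Away from the teeth, the deformed curve is a section of $\mc Y\times\PP^1$. Thus the pull-back of $\mc Z$ to $\mc C\times_O\mc W$ has a rational map to $X$. This map is defined above the generic points of $T_1$ and $T_2$, over \emph{every} point of $W_1$. There it restricts to $g$ and to $x_0$ respectively. For $i=0$, let $\alpha$ be the resulting zero-cycle minus $\deg(x)x_0$. It has the required specializations.

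\emph{4. Lifting the function.}
Suppose $i=1$. Let $W$ be a side of $W_1$, with end points $\omega,\omega'$. The sides are oriented so that $\omega\mapsto0$ and $\omega'\mapsto\infty$ on the first one. The corresponding component of the normalization of $\mc W$ is a smooth $O$-curve. It has sections $\tilde\omega,\tilde\omega'$ that lie above the nodes.

After a finite extension of $O$, this curve is open in a projective semistable curve $\overline{\mc W}$ \cite{Li}. On the closed fiber choose an $n$-th root of $\OO(\omega-\omega')$ that is trivial on the normalization of every component other than the closure of $W$. Multiplication by $n$ on the semi-abelian scheme $\Pic^0(\overline{\mc W}/O)$ is flat. So the root lifts after a further finite extension. It yields a rational function $u$ on $\overline{\mc W}$ with two properties. Locally, $u$ is an equation of $\tilde\omega-\tilde\omega'$ times an $n$-th power. On every other component, $u$ reduces to an $n$-th power.

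Let $\alpha_W$ be the chain defined by $u$ on the generic fiber of the pull-back of $\mc Z$, and put $\alpha=\sum_W\alpha_W$. Modulo $n$, the boundaries cancel at the nodes. So $\alpha$ defines a class in $M_1$.

We compute $s_{w_j}\alpha_W$ on a normal proper model of this curve that maps to $X$ and to $\overline{\mc W}$. Each component $D$ of its closed fiber contributes the tame symbol of $\{\pi,u\}$ along $D$.
\begin{itemize}
\item If $D$ lies above $\omega$ or $\omega'$, it is contracted in $X$ and contributes nothing.
\item If $D$ lies above any other closed point, the symbol is constant modulo $n$-th powers.
\item If $D$ dominates a component other than $W$, the symbol is an $n$-th power.
\item The components that dominate $W$ contribute $(\mc Z|_W,u|_W)$ for $j=1$. For $j=2$ they are contracted to $x_0$.
\end{itemize}
The chain $(\mc Z|_W,u|_W)$ vanishes unless $W$ lies above the first side. In that case the norm of $u|_W$ to $\PP^1$ has divisor $0-\infty$ modulo $n$, so it is $\tau$ times an $n$-th power. Hence $s_{w_1}\alpha=\lambda$ and $s_{w_2}\alpha=0$.

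In both cases the data and these identities descend to a finite extension $\kappa'$ of $\kappa(\PP^2)$. Proposition \ref{prop:hex} completes the proof. \qed

\section{One-cycles and flat cohomology}\label{sec:flat}
In this section $\Omega$ is an algebraically closed field of characteristic $p$.

\subsection{A Lefschetz lemma}
Let $\mc X$ be a projective variety of dimension $m\ge2$ over $\Omega$, with function field $E$. Fix $e\ge p$. Let $\kappa$ be the function field of the product of $m-1$ copies of the projective space of hypersurfaces of degree $e$. Let $T\subset\mc X_{\bar\kappa}$ be the generic complete intersection curve. Its function field $E^\sharp$ is the union of the fields $\kappa'E$ with $\kappa'/\kappa$ finite. If $E_1/E$ is finite and separable, then $E_1^\sharp=E_1\otimes_EE^\sharp$ is a field by Bertini's theorem.

\begin{lem}\label{lem:lef}
Let $n=p^r$. The map $E_1^*/n\to E_1^{\sharp*}/n$ is injective. Its image contains every $\Phi\in(\kappa'E_1)^*$ such that $n$ divides $w(\Phi)$ for all divisorial valuations $w$ of $\kappa'E_1$ that are trivial on $E_1$.
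\end{lem}
\begin{proof}
We write $E$ for $E_1$, and replace $\mc X$ and $T$ by the corresponding covers. Choose affine coordinates $y_1,\dots,y_m$ that form a separating transcendence basis. View the generic point $\xi$ as an $E$-point. Let $s_1,\dots,s_{m-1}$ be generic polynomials of degree at most $e$ over $E$ that vanish at $\xi$. The field $E(s)$ is obtained from $\kappa E$ by adjoining $m-1$ scale factors. Put $\ell_i=ds_i(\xi)$, and define
\[
\theta(g)=\frac{ds_1\wedge\dots\wedge ds_{m-1}\wedge dg}{dy_1\wedge\dots\wedge dy_m}.
\]
This is a derivation along $T$. The elements $\theta_j=\theta(y_j)$ are the signed maximal minors of $(\ell_1,\dots,\ell_{m-1})$, so they are algebraically independent over $E$. Thus $\theta(g)=0$ for $g\in E$ forces $dg=0$. Injectivity follows.

For the second assertion we may assume $n=p$, by induction on $r$. Put $h=\theta(\Phi)/\Phi$, an algebraic function of $s$. It suffices to find $g\in E^*$ with $h=\theta(g)/g$.

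\emph{1. The function $h$ is multilinear.}
Write $s_1=\ell_1+q$, where $q$ vanishes to order two at $\xi$. View $h$ as an algebraic function of $q$ over $L=E(\ell_1,s_2,\dots,s_{m-1})$. Let $w$ be a valuation above a prime divisor of the projective completion of the space of $q$. Let $R\subset\kappa'$ be the valuation ring of the restriction of $w$. Let $\OO$ be the local ring of the complete intersection $T_R$ at the center of $w$. It contains $E$, so the hypothesis applies to all divisorial valuations centered on $\Spec\OO$. We claim that
\begin{equation}\label{eq:h}
h=\sum_ju_j\theta_j\quad\text{with }u_j\in\OO.
\end{equation}

If the divisor is at finite distance, then $\OO$ is essentially smooth over $R$, and hence factorial. So $\Phi$ is a unit times a $p$-th power, which gives \eqref{eq:h}.

If the divisor is at infinity, the center of $w$ is an ordinary node of the closed fiber. After enlarging $\kappa'$, the completion of $\OO$ is $\hat R[[x_1,x_2]]/(x_1x_2-\pi^\mu)$ and
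\[
\Phi=c\,x_1^k\prod_j(x_1-b_j)^{m_j}\cdot u,
\]
where $c$ and the $b_j$ are constants and $u$ is a unit. The hypothesis at the horizontal divisors gives $p\mid m_j$. Comparing the branch on which $x_1$ is a unit with the vertical divisor on which $x_1/\pi$ is a unit gives $p\mid k$. So $d\log\Phi=d\log u$ relative to $R$, and \eqref{eq:h} follows by faithful flatness.

By \eqref{eq:h}, $h$ has no poles. Hence it is algebraic over $L$. Now take $w$ at infinity. Its restriction to $\kappa$ is the valuation along the divisor of singular curves. So the residue field of $\OO$ is algebraic over the field generated over $E$ by $s_2,\dots,s_{m-1}$ and the ratios of the coefficients of $q$. It does not involve $\ell_1$. Reducing \eqref{eq:h} modulo $w$, we see that $h$ is a linear function of $\ell_1$ that vanishes on the span of the other $\ell_i$.

The same argument applies to each $s_i$. Therefore $h$ is an alternating multilinear form in the $\ell_i$. That is, $h=\sum_j\alpha_j\theta_j$ with $\alpha_j\in\bar E$.

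\emph{2. The coefficients lie in $E$.}
Let $\nu\geq 0$ be minimal such that the $\beta_j=\alpha_j^{p^\nu}$ are separable over $E$. They lie in $E(s)(h)$, so they lie in $E$ by Bertini's theorem. If $\nu>0$, then
\[
0=\theta(h^{p^\nu})=\sum_{j,l}\frac{\partial\beta_j}{\partial y_l}\,\theta_l\theta_j^{p^\nu}.
\]
Every $\beta_j$ is then a $p$-th power in $E$, which contradicts minimality. So $\alpha=\sum\alpha_jdy_j$ is a rational form on $\mc X$, and its restriction to $T$ is $d\log\Phi$.

\emph{3. The form $\alpha$ is logarithmic.}
A regular logarithmic form $\sum a_it^i\,dt$ satisfies $a_{p-1}=a_0^p$. Since $e\ge p$, the $p$-jet of $T$ at $\xi$ is generic. So this identity holds for the pull-back of $\alpha$ along every formal arc at $\xi$.

Apply it to the arc $y=y(\xi)+tv+t^{p-1}v'$. The term $a_0^p$ is additive in $(v,v')$. The part of $a_{p-1}$ that is bilinear in $v$ and $v'$ is $\pm d\alpha(v,v')$. Hence $d\alpha=0$. The identity now says that $\alpha$ is fixed by the Cartier operator. Thus $\alpha=d\log g$ for some $g\in E^*$.
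\end{proof}

\subsection{Construction of the classes}
\begin{prop}\label{prop:gerbe}
Let $F$ be $\Omega$ or the function field of a curve over $\Omega$. Let $X$ be a smooth projective SRC variety of dimension at least two over $F$. Let $n=p^r$, and let $\psi:A_1(X_{\bar F})\to\ZZ/n$ be Galois invariant. Given finitely many integral curves in $X_{\bar F}$, there is $a\in H^2(X,\mu_n)$ whose degree on each of them is given by $\psi$.

Suppose in addition that $F=K\bar k$ for a global field $K$ with constant field $k$, that $X$ is defined over $K$, and that $\psi$ is invariant under the Galois group of $K$. Then $a$ can be taken to be defined over $K$.
\end{prop}
\begin{proof}
By invariance, $\psi$ is defined on one-cycles over every extension $L$ of $F$. It is compatible with specialization. Call $(\lambda,\Phi)\in C_1(L)\times L^*/n$ \emph{matched} if it lies in the subgroup generated by the pairs $(\partial\beta,1)$ and $(\Nm(z\cdot u),\Nm(u)^{\psi(z)})$. Matched pairs are preserved by field extension. By \eqref{eq:const} they are preserved by specialization, and they satisfy
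\begin{equation}\label{eq:match}
w(\Phi)=\psi(\partial_w\lambda)
\end{equation}
for all divisorial valuations $w$ trivial on $F$.

\emph{1. The cocycle.}
Let $\mc X$ be a normal projective model of $X$ over $\Omega$, and keep the notation above. Choose $x_0\in X(F)$. The field $E^\sharp$ is the function field of a curve over $\bar\kappa$. So Theorem \ref{thm:curve} gives $\gamma\in C_1(E^\sharp)$ with $\partial\gamma=\xi-x_0$.

By Theorem \ref{thm:known}(1), there is an \'etale cover $\{U_i\to X\}$, with $U_i$ connected, that carries families of rational curves from $x_0$ to the tautological point. These define chains $\gamma_i$ over $E_i=F(U_i)$ with $\partial\gamma_i=\xi-x_0$. We have $\partial_w\gamma_i=0$ whenever $w$ has a center on $U_i$.

By Theorem \ref{thm:curve} over $E_i^\sharp$, the chain $\gamma-\gamma_i$ is matched with some $\Phi_i$. Take $\kappa'$ so large that all these data are defined over the fields $\kappa'E_i$. By \eqref{eq:match}, $w(\Phi_i)=\psi(\partial_w\gamma)$ for every $w$ centered on $U_i$.

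Let $U_{ij}$ be a component of $U_i\times_XU_j$. Then $\Phi_i/\Phi_j$ has valuation divisible by $n$ at every $w$ centered on $U_{ij}$. By Lemma \ref{lem:lef} it comes from a unique $g_{ij}\in F(U_{ij})^*/n$. The generic curve meets every prime divisor of $U_{ij}$, and does so transversally. Hence $g_{ij}$ is a section of the \'etale sheaf $\Gm/n$. The cocycle $(g_{ij})$ defines
\[
a\in H^1_{\text{\'et}}(X,\Gm/n)=H^2(X,\mu_n).
\]

\emph{2. The degree.}
Let $C$ be one of the given curves. For $e$ large, $C$ is a component of multiplicity one of a complete intersection in $\mc X\otimes_\Omega\bar F$. Let $c^0$ be the coefficients of its equations. Consider the coefficients $c^0+sc'$, with $c'$ generic, and put $\kappa_0=\overline{\bar F(c')}$. This embeds $\kappa'$ in a finite extension of $\kappa_0(s)$.

The generic point of $C$ in a fiber above $s=0$ defines a valuation that is trivial on $F$ and has residue field $\kappa_0(C)$. It extends without ramification to the components of $C\times_XU_i$. Specialize everything along it. The chain $\gamma$ becomes a chain $\gamma_C$ whose boundary is the generic point of $C$ minus $x_0$. The $\Phi_i$ become functions $\phi_i$ that are matched with $\gamma_C-\gamma_i|_C$ and satisfy $\phi_i/\phi_j=g_{ij}|_C$.

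So on the normalization $\tilde C$, the class $a$ is represented up to sign by the divisor
\[
\sum_{x\in\tilde C}\ord_x(\phi_i)[x]=\sum_{x\in\tilde C}\psi(\partial_x\gamma_C)[x].
\]
Spread $\gamma_C$ out to a rational equivalence on $X\times\tilde C$ and push it forward to $X$. This gives $\sum_x\partial_x\gamma_C=\pm[C]$ in $\CH_1(X_{\kappa_0})$. The signs do not depend on $C$, so $a$ or $-a$ has the required degrees.

\emph{3. Descent to $K$.}
Take $\mc X$ defined over $k$. For fixed $T$, the class $a$ is independent of the other choices. Indeed, consider a second set of choices, marked with primes. Correct $\gamma'-\gamma$ by a chain over $F$ so that its boundary vanishes; such a chain has no residues. The result is matched with some $\Psi\in E^{\sharp*}/n$. On a common refinement of the covers, $\Phi_i'/(\Phi_i\Psi)$ is a section of $\Gm/n$, by the argument of Step 1.

Frobenius extends to an automorphism of $\bar\kappa$ that preserves $T$. Therefore $a$ is Frobenius invariant. It descends by the Hochschild--Serre sequence for $\bar k/k$.
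\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
We may assume $\dim X\geq2$, by taking a product with $\PP^2$.

Let $z_1,\dots,z_m$ be linearly independent in $A_1(X_{\bar L})/p$. Proposition \ref{prop:gerbe} over $\bar L$ gives classes $a_j\in H^2(X_{\bar L},\mu_p)$ with $a_j\cdot z_i=\delta_{ij}$. Their images under $d\log$ have the same degrees. So $m\le\dim H^1(X,\Omega^1_X)$, and $A_1(X_{\bar L})/p$ is finite. For $\ell\ne p$, the group $A_1(X_{\bar L})/\ell$ is finite by Theorem \ref{thm:known}(5). Finite generation now follows from Lemma \ref{lem:dd}(3).

For $n=p^r$, apply Proposition \ref{prop:gerbe} to a finite set of generating curves. For $n$ prime to $p$, apply Theorem \ref{thm:known}(5). The resulting invariant class descends to $L$, because $H^1(X_{\bar L},\mu_n)=0$ and $H^3(L,\mu_n)=0$.
\end{proof}

\section{One-cycles on partial models}\label{sec:model}
From now on $K=k(B)$, where $B$ is a smooth projective geometrically connected curve over a finite field $k$. We write $\varphi$ for the Frobenius of $\bar k/k$ and put $F=K\bar k$. Let $X$ be a smooth projective SRC variety over $K$ of dimension $d\geq 3$.

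Fix a finite non-empty set $S\subset B$ with complement $U$. We assume that $X$ has a smooth projective model $\mc X\to U$, and that $P$ extends over $U$ with the properties of Theorem \ref{thm:known}(1) on every fiber.

\subsection{Setup}
An \emph{arc} is a closed point $x$ of $X\otimes K_v^h$, where $v\in S$ and $K_v^h$ is the henselization. Equivalently, it is a branch above $v$ of the closure of a closed point of $X$. Let $\Sigma$ be a finite set of arcs.

Start with a projective model over $B$ that extends $\mc X$, and repeatedly blow up the centers of these arcs. After finitely many steps the centers are distinct smooth points of the model over $k$. Moreover, at each center there are coordinates $(t,y_1,\dots,y_d)$ in which the reduced fiber is $t=0$ and the arc is $y=0$. Blow up $N$ more times. The chart $y=t^Ny'$ contains a divisor $E_x\cong\AAA^d_{k_x}$, where $k_x$ is the residue field of the center. Put
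\[
V=V(\Sigma,N)=\mc X\cup\bigcup_{x\in\Sigma}E_x,\qquad \bar V=V_{\bar k}.
\]
Then $V$ is a smooth quasi-projective $k$-variety.

The \emph{tube} of $x$ is the set of points of $X(\bar K_v)$ that specialize into $E_x$. It is a neighborhood of the points above $x$. We say that a proper one-cycle on $\bar V$ has \emph{type} $\sum m_xx$ if its intersection number with every geometric component of $E_x$ is $m_x$.

\begin{lem}\label{lem:local}
Fix $\Sigma$ and $a\in H^2(\mc X,\mu_n)$. The following hold for all large $N$.
\begin{enumerate}
\item Let $Z$ be a linear combination of maps from smooth projective $k$-curves to $V$ that are transverse to all $E_x$. If $Z$ has type $\sum m_xx$, then the class of its generic fiber in $\prod_{v\in S}\CH_0(X_{K_v})$ is $\sum m_xx$.
\item The class $a_{\bar k}$ extends to $\bar a\in H^2(\bar V,\mu_n)$ in such a way that, for every $Z$ of type $\sum m_xx$,
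\[
\bar a\cdot(\varphi Z-Z)=\pm\sum_xm_x\inv a(x)\quad\text{in }\ZZ/n\cong\tfrac1n\ZZ/\ZZ.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $e$ be the multiplicity of $E_x$ in its fiber. A transverse branch with residue field $k'\supset k_x$ has the form $y=t^Ng(t)$ with $g\in k'[[t]]^d$. It defines a $K_vk'$-point of $\Hilb^eX$. By Weierstrass preparation, these points tend to the point given by $g=0$ as $N\to\infty$, uniformly in $g$ and $k'$.

By Lemma \ref{lem:open}, it suffices to find a very free curve through this last point in the smooth locus of $\Hilb^eX_{\bar K_v}$. The subscheme is curvilinear, since its algebra is generated by $t$. As $d\geq3$, it lies on a smooth rational curve $C\subset X_{\bar K_v}$ whose normal bundle $\mc N$ is as positive as we wish; see \cite[IV.3]{Ko96} and \cite{HT}. Choose $\pi:C\to\PP^1$ of degree $e$ that has this subscheme as a fiber. The fibers of $\pi$ form a curve in $\Hilb^eX$. Along it, the tangent bundle is an extension of $\pi_*\mc N$ by the restriction of $T_{\PP^e}$ to a line. So the curve is very free.

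(2) Let $L$ be the henselian residue field of $x$. Write $a(x)=\chi\cup t$, where $\chi\in H^1(k_x,\ZZ/n)$ corresponds to $\inv a(x)$. Use $t$ to view $\mc X$, near $x$, as a smooth scheme over $L$ with a rational point $x$. The Brauer class $a-a(x)$ vanishes at $x$. By Hensel's lemma applied to a Severi--Brauer scheme, it vanishes at all sufficiently close points with values in henselian extensions of $L$.

For large $N$, one such point is given by the fraction field of the henselization of $V$ at the generic point of $E_x$. By purity for the Brauer group \cite{Ce}, the boundary of $a$ in $H^3_{E_x}(V,\mu_n)$ is therefore $\pm\chi\cup[E_x]$.

Now compare the localization triangles for $V$ and $\bar V$ by means of the triangle
\[
R\Gamma(V,\mu_n)\to R\Gamma(\bar V,\mu_n)\xrightarrow{\varphi-1}R\Gamma(\bar V,\mu_n).
\]
We obtain an extension $\bar a$ with $(\varphi-1)\bar a=\pm\sum_x\inv a(x)\,[E_x^0]$, where $E_x^0$ is one geometric component of $E_x$. The formula follows.
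\end{proof}

\subsection{Invariance up to vertical cycles}
Fix $x_0\in X(F)$.

\begin{prop}\label{prop:transport}
For $v\in S$ let $z_v$ be a zero-cycle on $X\otimes K_v^h$, of degree $\delta$ independent of $v$. There is a finite set $\Sigma$, containing the arcs of $x_0$ and of the $z_v$, with the following property. For every $N$, there is $Z\in A_1(\bar V)$ of type $\sum_vz_v$ such that $\varphi Z-Z$ is the class of a vertical cycle.
\end{prop}
\begin{proof}
\emph{1. Choice of chains.}
The ring $\prod_{v\in S}K_v^h\otimes_k\bar k$ is a product of algebraic extensions of $F$. So Theorem \ref{thm:curve} holds over it. Choose a chain $c$ over this ring and a chain $\gamma$ over $F$ with
\[
\partial c=(z_v)_v-\delta x_0,\qquad \partial\gamma=\delta(\varphi x_0-x_0).
\]
Then $\lambda=\varphi c-c+\gamma$ has boundary zero. By Theorem \ref{thm:curve} again, $\lambda$ is the sum of a constant chain and of boundaries $\partial\{f,g\}$ of symbols on surfaces.

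All these data are defined over $F'=\prod_vK_v'\otimes_k\bar k$, for finite extensions $K_v'\subset K_v^h$ of $K$. The places of $F'$ above $S$ fall into two $\varphi$-stable sets. The set $S'$ consists of those given by the embeddings $K'_v\subset K_v^h$, and $S''$ consists of the others. Each place of $F$ above $S$ lies below exactly one place of $S'$, and the local degree is one.

Let $\Sigma$ consist of all arcs of a finite set of closed points of $X$. We include the images of $x_0$, of the $z_v$, and of the zeros and poles in $c$ and $\gamma$. We also include finitely many points that are specified in Step 4.

\emph{2. From chains to cycles.}
A zero-cycle on $X_F$ whose points lie in the tubes, at all places above $S$, has proper closure in $\bar V$. For such cycles, write $\equiv$ for equality in $A_1(\bar V)$ modulo vertical classes. Let $\Tr$ denote push-forward to $X_F$.

Let $C\to X$ be a proper normal curve over $F'$, with rational functions $u,u'$. Write $u\approx u'$ at a place if $|u/u'-1|<1$ at all points of $C$ outside the tubes. If $u\approx1$ at every place above $S$, then $\Tr\dv u\equiv0$. Indeed, the divisors of $1+\tau(u-1)$ stay in the tubes for $|\tau|\le1$. So they form a family in $\bar V$ that is proper over $\AAA^1_{\bar k}$.

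Now let $(C,u)$ have its zeros and poles over $\Sigma$. Choose $\tilde u$ with $\tilde u\approx u$ on $S'$ and $\tilde u\approx1$ on $S''$. Since $u^{\pm1}$ is bounded outside the tubes, we can take $\tilde u=1+\eta(u-1)$, where $\eta\in F'$ is close to $1$ on $S'$ and close to $0$ on $S''$. Put
\[
\rho(C,u)=\Tr\dv\tilde u.
\]
Up to $\equiv$, this does not depend on $\tilde u$. Hence $\rho$ is additive, is compatible with norms and with $\varphi$, and vanishes on constant chains. If $(C,u)$ is defined over $F$, then $\Nm_{F'/F}\tilde u\approx u$ at all places above $S$. Thus $\rho(\gamma)\equiv\partial\gamma$.

Let $Z$ be the closure of $\delta x_0+\rho(c)$. The same linear interpolation, carried out at each place separately, shows that $Z$ has the type of $\delta x_0+\partial c$. This type is $\sum z_v$. Moreover
\[
\varphi Z-Z\equiv\partial\gamma+\rho(\varphi c-c)\equiv\rho(\lambda).
\]
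It remains to prove that $\rho(\partial\{f,g\})\equiv0$.

\emph{3. Polygons.}
Let $z$ be a correspondence from $\AAA^m_{F'}$ to $X$ that is finite and flat near certain rational points, called vertices. Assume that its fibers at the vertices lie over $\Sigma$. Two vertices $y,y'$ define a chain: restrict $z$ to the line $y+x(y'-y)$ and take the function $(x-1)/x$. Put $[y,y']=y+\eta(y'-y)$. Using $\tilde u=(x-\eta)/x$, we see that $\rho$ of this chain is $\Tr(z[y,y']-z(y))$.

We claim that these classes add up to zero around any closed polygon. It suffices to show, for three vertices, that
\[
\Tr\bigl(z[y,y']+z[y',y'']\bigr)\equiv\Tr\bigl(z[y,y'']+z(y')\bigr).
\]
Let $\ell(x)$ be the line with $\ell(0)=y'$ and $\ell(1)=[y,y'']$. The function
\[
\frac{(x-\eta)(x-1+\eta)}{x(x-1)}=1+\frac{\eta(1-\eta)}{x(x-1)}
\]
is $\approx1$ at every place above $S$. So the right hand side is $\equiv\Tr\bigl(z(\ell(\eta))+z(\ell(1-\eta))\bigr)$. At every such place, $\ell(\eta)$ and $[y',y'']$ are close to the same vertex. The same holds for $\ell(1-\eta)$ and $[y,y']$. Linear interpolation between these points stays in the tubes, which proves the claim.

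\emph{4. Symbols.}
If $f$ and $g$ are algebraically dependent, then $\partial\{f,g\}$ is a constant chain. Otherwise, let $W$ be the normalization of the graph of $(f,g)$ in $X\times\PP^1\times\PP^1$. Finitely many curves $D\subset W$ are contracted in $\PP^1\times\PP^1$. Choose a smooth projective toric surface $\Theta\to\PP^1\times\PP^1$ whose fan contains the rays through the non-zero vectors $(\ord_Df,\ord_Dg)$. The normalized graph $W'$ of $W\dashrightarrow\Theta$ is then finite, hence flat, near the fixed points of $\Theta$. We include its fibers at these points in $\Sigma$.

Along a boundary curve $\Theta_i$, write $\{f,g\}$ in monomial coordinates. The tame symbol along a divisor of $W'$ centered on $\Theta_i$ is, up to sign, the coordinate of $\Theta_i$ raised to the multiplicity of the divisor in the pull-back of $\Theta_i$. It is constant if the divisor is contracted. So, up to a constant chain, $\partial\{f,g\}$ is the chain obtained by restricting the correspondence $W'$ to the oriented boundary of $\Theta$.

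Finally, use Cox coordinates $\AAA^m\dashrightarrow\Theta$. Lift each fixed point to the point with two coordinates $0$ and all others $1$. The line through two consecutive lifts maps birationally onto the corresponding boundary curve. Step 3 now gives $\rho(\partial\{f,g\})\equiv0$.
\end{proof}

\subsection{Descent to the finite field}
The next proposition is a version of \cite[Theorem 7]{KT} for the non-proper variety $V$.

\begin{prop}\label{prop:descent}
Assume that $\Sigma$ contains the arcs of $x_0$. Then every $\varphi$-invariant class in $A_1(\bar V)$ is a linear combination of classes of maps from smooth projective $k$-curves that are transverse to all $E_x$.
\end{prop}
\begin{proof}
We work with the stack of maps $f:C\to\bar V$ from connected projective nodal curves.

\emph{1. Free maps.}
Let $D$ be an effective divisor in the smooth locus of $C$. Consider
\[
H^0(C,f^*\Omega_V\otimes\omega_C(D))\to H^0(C,\Omega_C\otimes\omega_C(D)).
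\]
Call $f$ \emph{$D$-free} if no non-zero section $\sigma$ has image supported in at most one point. Call it \emph{free} if it is $0$-free. By Serre duality, $D$-freeness says that deformations with prescribed restriction to $D$ are unobstructed, and that they smooth every node. This is an open condition. A free map is a smooth point of the stack, and the general member of its component has smooth domain.

Attach $q_j$-free maps to $C$ by gluing $q_j$ to distinct smooth points $p_j\notin D$. Let $\xi_j$ be their derivatives at $q_j$. A section $\sigma$ on the union, with image supported in at most one point, vanishes on the attached curves. The torsion part of its image at $p_j$ is then $\sigma(p_j)(\xi_j)$. So the union is $D$-free in each of two cases:
\begin{itemize}
\item $f$ is $D$-free;
\item the functionals $\sigma\mapsto\sigma(p_j)(\xi_j)$ span the dual of $H^0(C,f^*\Omega_V\otimes\omega_C(D))$, even after any one of them is removed.
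\end{itemize}

\emph{2. A semigroup of components.}
For a component $H$ of the free locus, let $H_r$ be the stack of its members with $r$ marked smooth points. It is smooth and irreducible. Call $H$ \emph{good} if the general $(f,q)\in H_1$ is $q$-free and $H_1\to\bar V$ has geometrically irreducible generic fiber. That generic fiber is normal. So it suffices to check the last condition on a subfamily that dominates $\bar V$. A \emph{tooth} is a $q$-free pointed map in a good component.

Let $H$ and $H'$ be good. The members of $H$ with a tooth from $H'$ attached form an open substack of $H_1\times_{\bar V}H_1'$. It is smooth over $H_1$ with irreducible generic fiber, hence irreducible. So it lies in a single component $H+H'$. Marking a further point on the first curve shows that $H+H'$ is good. The point of attachment does not matter, so the good components form a commutative semigroup. Let $G$ be its group completion.

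The vertical curves in $P$ give a good component. To get a horizontal one, attach vertical curves to the closure of $x_0$ and smooth the comb. This gives a section whose normal bundle has no $H^1$. Attach to it two further members of $P$, in distinct fibers, and mark their end points $q_1,q_2$. The result is $(q_1+q_2)$-free. Indeed, on a vertical leg $\sigma$ can only be a horizontal covector times $dx/x$. Its residue at the node must vanish, by the condition on the section. Let $H^s$ be the component of these curves. By Theorem \ref{thm:known}(1), $H^s_2\to\bar V\times\bar V$ has geometrically irreducible generic fiber.

Two consequences follow. First, $H^s$ is good, and it contains teeth that are sections through any given point of $\mc X_{\bar k}$. Second, attaching a tooth from $H^s$ to any $q$-free map gives a member of a good component; to see this, mark a point on that tooth.

The derivatives of teeth therefore span the tangent space at every point of $\mc X_{\bar k}$. The same holds at a point of $E_x$ that lies on a proper curve. Indeed, such a curve is horizontal. Attaching teeth over $U$ makes its normalization good and $2q$-free at the given point $q$. We only consider maps into the open set where derivatives of teeth span. It contains all proper curves.

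\emph{3. The class of a map.}
For any $f$, we can attach a collection $\alpha$ of teeth so that $f\cup\alpha$ is free and lies in a good component. Define $[f]\in G$ as this component minus the sum of the components of the teeth. Two disjoint collections give the same element, as one sees by attaching both. So $[f]$ is well defined. It is constant in connected families, because teeth follow their points of attachment.

Suppose that $f$ is glued from $f'$ and $f''$ at one point. After adding teeth, $f''$ is itself a tooth. So $[f]=[f']+[f'']$.

Suppose next that $f'$ is obtained from $f$ by identifying two points $p_1,p_2$. We claim that $[f']-[f]$ is an element $\epsilon\in G$ independent of all data. After adding teeth, we may assume that $f$ is $(p_1+p_2)$-free and lies in a good component $H$. Attach a tooth from $H^s$ to $f'$, and let the point of attachment tend to the new node. The limit is $f$ glued at $p_1,p_2$ to a member of $H^s_2$ whose marked points lie on a contracted line. It belongs to the open part of $H_2\times_{\bar V\times\bar V}H^s_2$ on which the first map is $(p_1+p_2)$-free. This part is irreducible. So $[f']-[f]$ depends only on $H$. It is unchanged when $H$ is replaced by $H+H'$, which proves the claim.

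\emph{4. Comparison with $A_1(\bar V)$.}
A constant map from $\PP^1$ degenerates to two copies of itself, so its class is zero. By degenerating the domain to a rational nodal curve, we see that every constant map has class in $\ZZ\epsilon$.

Let $C\to\bar V$ be a map from a smooth curve, and let $C'\to C$ be a finite map of smooth curves of degree $m$. Map $C'$ birationally onto a curve in $C\times\PP^1$. After adding general fibers $\{x\}\times\PP^1$, this curve is linearly equivalent to a reduced union of $m$ sections and some fibers. We may assume that the linear system is very ample. Both reduced curves are limits of smooth members. Semistable reduction and Step 3 then give $[C']=m[C]$ in $G/\ZZ\epsilon$.

Hence the image of $[f]$ in $G/\ZZ\epsilon$ depends only on the cycle $f_*[C]$, and it does so additively. By semistable reduction again, it depends only on the class of this cycle in $A_1(\bar V)$. Thus $G/\ZZ\epsilon\cong A_1(\bar V)$. The arithmetic genus is additive on $G$ and takes the value $1$ on $\epsilon$. We obtain a $\varphi$-equivariant isomorphism
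\[
G\cong A_1(\bar V)\times\ZZ.
\]

\emph{5. Descent.}
An invariant class now lifts to an invariant element $H-H'$ of $G$. Adding the conjugates of $H'$ to both terms, we may assume that $H'$ is invariant. Then $H+H''=\varphi H+H''$ for some $H''$, which we may likewise take invariant. So our element is a difference of two invariant good components.

Let $f$ be a general member of one of them, and let $D$ be twice the reduced preimage of $\bigcup E_x$. Attach many vertical teeth, and the same large number of sections from each conjugate of $H^s$. The result is $D$-free and lies in an invariant component. Its general deformation is transverse to all $E_x$. We do this to both components, with the same numbers of teeth.

An invariant component is geometrically irreducible over $k$, and it is generically a variety once enough points are marked. By the Lang--Weil estimates, it has smooth transverse members over the extensions of $k$ of degrees $r$ and $r+1$, for large $r$. View these two curves as $k$-curves. Their difference represents the class of the component.
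\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $X$ by $X\times\PP^3$ changes neither $\CH_0$ nor $\Br$. So assume $\dim X\geq3$. The sequence is a complex by global reciprocity. Let $(z_v)_v$ be orthogonal to $\Br(X)$. Orthogonality to $\Br(K)$ shows that all $z_v$ have the same degree $\delta$.

\emph{1. Choices.}
Let $\Lambda$ be the group of Galois coinvariants of $A_1(X_{\bar K})$. It is finitely generated by Theorem \ref{thm:flat}. Let $n$ be the order of its torsion subgroup, so that $\Lambda_{\rm tors}$ injects into $\Lambda/n$. For each of the finitely many $\psi:\Lambda\to\ZZ/n$, Theorem \ref{thm:flat} gives $a_\psi\in H^2(X,\mu_n)$ with degree function $\psi$.

Choose $S$ as in Section \ref{sec:model}, so large that every $a_\psi$ extends to $\mc X$. The places outside $S$ contribute nothing to the pairing with $a_\psi$. Hence
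\begin{equation}\label{eq:BM}
\sum_{v\in S}\inv_va_\psi(z_v)=0.
\end{equation}

Every finite extension of $K_v$ is the completion of an extension of $K_v^h$ of the same degree. The points of $X$ over the latter field are dense in its points over the former. So, by Lemma \ref{lem:open}, we may assume that $z_v$ is a cycle over $K_v^h$ for $v\in S$. Take $\Sigma$ from Proposition \ref{prop:transport}. Then take $N$ so large that Lemma \ref{lem:local} holds for all $a_\psi$.

\emph{2. The obstruction class.}
Specializing to a fiber over $U$ defines a Galois equivariant map $\iota:A_1(X_{\bar K})\to A_1(\bar V)$. It does not depend on the fiber. By Theorem \ref{thm:known}(4), its image contains all vertical classes. So Proposition \ref{prop:transport} gives $Z$ of type $\sum_{v\in S}z_v$ and $\nu\in A_1(X_{\bar K})$ with
\[
\varphi Z-Z=\iota(\nu).
\]

\emph{3. Vanishing of the obstruction class.}
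A line bundle on $X$ extends to $V$, so it has degree zero on $\varphi Z-Z$. Therefore the sum of the Galois conjugates of $\nu$ is numerically trivial. By Lemma \ref{lem:dd}(3), the image of $\nu$ in $\Lambda$ is torsion. By Lemma \ref{lem:local}(2) and \eqref{eq:BM},
\[
\psi(\nu)=\bar a_\psi\cdot(\varphi Z-Z)=0
\]
for every $\psi$. So $\nu$ vanishes in $\Lambda$, and $\iota(\nu)=(\varphi-1)\iota(\nu')$ for some $\nu'$.

The class $Z-\iota(\nu')$ is $\varphi$-invariant and has type $\sum_{v\in S}z_v$. Proposition \ref{prop:descent} and Lemma \ref{lem:local}(1) give a zero-cycle $z$ on $X$ that is rationally equivalent to $z_v$ over $K_v$ for all $v\in S$. In particular $\deg z=\delta$. By Theorem \ref{thm:known}(3), $z$ is also rationally equivalent to $z_v$ for $v\notin S$. This proves exactness.

\emph{4. Completions.}
Let $(z_v)\in\prod_v\widehat{\CH_0(X_{K_v})}$ be orthogonal to $\Br(X)$. The degrees of the $z_v$ in $\widehat\ZZ$ agree. After subtracting a $\widehat\ZZ$-multiple of a closed point of $X$, we may assume that this degree lies in $\ZZ$. By Lemma \ref{lem:dd}(1), $\CH_0(X_{K_v})$ is the direct sum of $\ZZ$ and a group of finite exponent. So each $z_v$ lies in $\CH_0(X_{K_v})$, and the first part applies.
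\end{proof}

\section{Examples and questions}\label{sec:ex}
Theorem \ref{thm:main} applies to all geometrically rational smooth projective varieties. It also applies to smooth Fano complete intersections whose defining degrees are smaller than $p$, since these are SRC \cite{STZ}. Nothing has to be checked at the places of bad reduction. Here is a consequence for rational points.

\begin{cor}
The Brauer--Manin obstruction is the only obstruction to the Hasse principle for smooth cubic surfaces over any global function field, including those of characteristic $3$.
\end{cor}
\begin{proof}
An adelic point orthogonal to the Brauer group gives a zero-cycle of degree one, by Theorem \ref{thm:main}. A smooth cubic surface with such a cycle has a rational point, over any field \cite[Theorem 5.3]{AS}.
\end{proof}

Three questions are not settled here. The first is the $p$-adic integral Tate conjecture for one-cycles on a smooth projective model of $X$, which our argument bypasses. The second is the injectivity of the cycle class map for zero-cycles over $K_v$, asked in \cite{Ti}. The third is Colliot-Th\'el\`ene's conjecture on rational points of SRC varieties, since the last step of Proposition \ref{prop:descent} produces only zero-cycles.

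\begin{thebibliography}{Ko03}
\bibitem[AS]{AS} V. Alexeev and S. Schreieder, \emph{Two proofs of the Cassels--Swinnerton-Dyer conjecture for cubic surfaces}, arXiv:2609.15930.
\bibitem[BS]{BS} S. Bloch and V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem[Ce]{Ce} K. \v Cesnavi\v cius, \emph{Purity for the Brauer group}, Duke Math. J. 168 (2019).
\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Conjectures de type local-global sur l'image des groupes de Chow dans la cohomologie \'etale}, Proc. Sympos. Pure Math. 67 (1999).
\bibitem[dJS]{dJS} A. J. de Jong and J. Starr, \emph{Every rationally connected variety over the function field of a curve has a rational point}, Amer. J. Math. 125 (2003).
\bibitem[EW]{EW} H. Esnault and O. Wittenberg, \emph{On the cycle class map for zero-cycles over local fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
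\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).
\bibitem[HT]{HT} B. Hassett and Y. Tschinkel, \emph{Weak approximation over function fields}, Invent. Math. 163 (2006).
\bibitem[HW]{HW} W. Hu and P. Wu, \emph{The integral Hodge conjecture for one-cycles on rationally connected varieties}, arXiv:2612.11775.
\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[Ko99]{Ko99} J. Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. 150 (1999).
\bibitem[Ko03]{Ko03} J. Koll\'ar, \emph{Rationally connected varieties and fundamental groups}, in Higher dimensional varieties and rational points, Bolyai Soc. Math. Stud. 12 (2003).
\bibitem[KS]{KS} J. Koll\'ar and E. Szab\'o, \emph{Rationally connected varieties over finite fields}, Duke Math. J. 120 (2003).
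\bibitem[KT]{KT} J. Koll\'ar and Z. Tian, \emph{Stable maps of curves and algebraic equivalence of 1-cycles}, arXiv:2302.07069.
\bibitem[Li]{Li} Q. Liu, \emph{Stable reduction of finite covers of curves}, Compos. Math. 142 (2006).
\bibitem[Ro]{Ro} M. Rost, \emph{Chow groups with coefficients}, Doc. Math. 1 (1996).
\bibitem[Sa]{Sa} S. Saito, \emph{Some observations on motivic cohomology of arithmetic schemes}, Invent. Math. 98 (1989).
\bibitem[STZ]{STZ} J. Starr, Z. Tian and R. Zong, \emph{Weak approximation for Fano complete intersections in positive characteristic}, Ann. Inst. Fourier 72 (2022).
\bibitem[Ti]{Ti} Z. Tian, \emph{Local-global principle and integral Tate conjecture for certain varieties}, arXiv:2211.15915.
\bibitem[TX]{TX} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.
\bibitem[Wi]{Wi} O. Wittenberg, \emph{Z\'ero-cycles sur les fibrations au-dessus d'une courbe de genre quelconque}, Duke Math. J. 161 (2012).
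\end{thebibliography}

\end{document}
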